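\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\G}{\Gamma}
\newcommand{\A}{\boldsymbol{A}}
\newcommand{\T}{\boldsymbol{T}}
\newcommand{\LL}{\boldsymbol{L}}
\newcommand{\e}{\boldsymbol{e}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\Bl}{\mathcal{B}}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{On Almost Distance-Regular Graphs of Bounded Valency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Keywords: Distance-regular graph; Partial distance-regularity; Eigenvalues; Girth; Bannai--Ito conjecture

\noindent 2020 Mathematics Subject Classification: 05E30, 05C50

\begin{abstract}
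\noindent A connected regular graph with $d+1$ distinct eigenvalues is distance-regular as soon as it is distance-regular up to distance $d-1$. Dalf\'o, Van Dam, Fiol, Garriga, and Gorissen proved this and asked how far $d-1$ can be lowered. We show that if a graph of valency $k\ge3$ is distance-regular up to distance $0.99d$, then $d\le\exp(Ck^{10})$ for an absolute constant $C$. Thus, for bounded valency and large $d$, the threshold drops from $d-1$ to $0.99d$, and only cycles reach it. As a special case we obtain a new proof of the Bannai--Ito conjecture, with a single-exponential diameter bound in place of the known tower bound. We also show that every connected regular graph of valency at least three has girth at most $1.96d+8$.
\end{abstract}

\section{Introduction}

Distance-regular graphs \cite{bcn,dkt} can often be recognized from part of their regularity together with some spectral information. Dalf\'o, Van Dam, Fiol, Garriga, and Gorissen \cite{ddfgg} studied this for $m$-partially distance-regular graphs, in which the distance-$i$ matrix is a polynomial of degree $i$ in the adjacency matrix for all $i\le m$. For a graph with $d+1$ distinct eigenvalues, they showed that $m=d-1$ forces distance-regularity, and that $m=d-2$ does so if the graph is bipartite \cite[Props.~3.4 and 3.5]{ddfgg}. Their Problems 1 and 2(b) ask for the smallest such $m$, for partially distance-regular and for $m$-walk-regular graphs. Abiad, Van Dam, and Fiol \cite{adf} lowered both values by one under extra conditions on the preintersection numbers.

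Here we lower the threshold by a constant factor when the valency $k$ is small compared with $d$. Our main result, Theorem \ref{main}, states that
\[
k\ge3\quad\mbox{and}\quad m\ge0.99\,d\qquad\mbox{imply}\qquad d\le\exp(Ck^{10}).
\]
The case $m=d$ is the Bannai--Ito conjecture that there are finitely many distance-regular graphs of each valency $k\ge3$, which was proved by Bang, Dubickas, Koolen, and Moulton \cite{bdkm}. A good bound on the diameter is asked for in \cite[\S18.7]{dkt}. Chen \cite{chen} notes that the proof in \cite{bdkm} gives an exponential tower of height $O(k^2)$, and we know of no better general bound. Our proof does not use the result of \cite{bdkm}.

One step of the proof holds for all valencies at once. It shows that the girth $g$ of a connected regular graph with $k\ge3$ is at most $1.96d+8$. The earlier results of this kind that we know, beginning with Feit and Higman \cite{fh}, concern $g\ge2d-2$; see Damerell and Georgiacodis \cite{dg}, Fuglister \cite{fug}, and Cioab\u a, Koolen, and Nozaki \cite{ckn}.

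We cut the known part of the intersection array into a head, inner blocks, and a tail, as in \cite{bkm,bdkm}. Section \ref{sec:pre} introduces these, and also sharpens a result of \cite{ddfgg} on punctual distance-regularity. In Section \ref{sec:inner} we show that inner blocks are short. Section \ref{sec:head} bounds the head by a $2$-adic argument, and Section \ref{sec:tail} shows that a long tail forces distance-regularity. The pieces are combined in Section \ref{sec:main}, where we also state what remains open.

\section{Preliminaries}\label{sec:pre}

All graphs are finite, simple, and connected. Unless we say otherwise, $\G$ is regular of valency $k\ge3$. It has $n$ vertices, distance function $\partial$, diameter $D$, and distance matrices $\A_i$, with $\A=\A_1$. The set of vertices at distance $i$ from $u$ is $\G_i(u)$. All constants implied by $O(\cdot)$ are absolute.

\subsection{The spectrum and the recurrence matrix}

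Let $k=\lambda_0>\dots>\lambda_d$ be the distinct eigenvalues of $\G$, so that $D\le d$, and let $Z=\prod_i(x-\lambda_i)$. The \emph{weight} $w(\lambda)$ of an eigenvalue is its multiplicity divided by $n$, and $\mu$ is the probability measure with these weights. As $n\le k^{d+1}$, we have $w(\lambda)\ge k^{-d-1}$. The eigenvalues are algebraic integers, and conjugate eigenvalues have equal weights. Hence, if $S$ consists of all eigenvalues whose weight lies in a given interval, then
\begin{equation}\label{disc}
\prod_{\lambda,\lambda'\in S,\ \lambda<\lambda'}(\lambda-\lambda')^2\quad\mbox{is a positive integer.}
\end{equation}

The \emph{predistance polynomials} $p_0,\dots,p_d$ are the orthogonal polynomials of $\mu$, normalized by $\int p_i^2\,d\mu=p_i(k)$. They satisfy
\begin{equation}\label{rec}
xp_i=\beta_{i-1}p_{i-1}+\alpha_ip_i+\gamma_{i+1}p_{i+1}\qquad(0\le i<d),
\end{equation}
with $\alpha_i+\beta_i+\gamma_i=k$, $\beta_{-1}=\gamma_0=\beta_d=0$, and $\beta_{i-1},\gamma_i>0$ for $1\le i\le d$; see \cite{ddfgg,adf}. Let $\T$ be the symmetric tridiagonal matrix, indexed by $0,\dots,d$, with $\T_{ii}=\alpha_i$ and $\T_{i-1,i}=\sqrt{\beta_{i-1}\gamma_i}$. Its leading principal submatrix of order $i$ has characteristic polynomial $P_i$, the monic multiple of $p_i$, and $P_{d+1}=Z$. The polynomials $\hat p_i=P_i/\kappa_i$, with $\kappa_i=\T_{01}\cdots\T_{i-1,i}$, are orthonormal. The vectors
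\[
\vv_\lambda=\sqrt{w(\lambda)}\,\big(\hat p_0(\lambda),\dots,\hat p_d(\lambda)\big)
\]
form an orthonormal basis of eigenvectors of $\T$. We use interlacing in the following form: deleting $j$ indices from a symmetric matrix lowers the number of eigenvalues in a half-line by an amount between $0$ and $j$.

\subsection{Punctual and partial distance-regularity}

For $i\le D$, the graph is \emph{$i$-punctually distance-regular} if $\A_i=p_i(\A)$. For $m\le D$, it is \emph{$m$-partially distance-regular} if this holds for all $i\le m$. Equivalently, the intersection numbers $c_i$ $(i\le m)$ and $a_i,b_i$ $(i<m)$ are well-defined, and then they equal $\gamma_i,\alpha_i,\beta_i$ \cite{ddfgg,adf}.

By \cite[Prop.~3.7]{ddfgg}, it suffices to check the distances $2m-d,\dots,m$. In fact two distances suffice. A related criterion for sums of distance matrices is given in \cite{dual}.

\begin{propo}\label{two}
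Let $1\le m\le D$. If $\G$ is $(m-1)$- and $m$-punctually distance-regular, then it is $m$-partially distance-regular.
\end{propo}
\begin{proof}
The matrix $p_i(\A)$ vanishes on pairs at distance more than $i$. Solving (\ref{rec}) for $p_{i-1}$ and using downward induction, we see that for $i\le m$ it also vanishes on pairs at distance less than $i$. Put $s=p_0+\dots+p_{m-1}$. Summing (\ref{rec}) gives $(\A-k\boldsymbol I)s(\A)=\gamma_m\A_m-\beta_{m-1}\A_{m-1}$. So column $u$ of $s(\A)$ is harmonic at all vertices within distance $m-2$ of $u$. It equals $1$ on $\G_{m-1}(u)$, which is nonempty because $p_{m-1}(k)>0$. By the maximum principle it equals $1$ on the ball of radius $m-1$. Hence $p_i(\A)=\A_i$ for all $i<m$.
\end{proof}

\subsection{Head, inner blocks, and tail}

From now on $\G$ is $m$-partially distance-regular with $m\ge2$, and we write $a=a_1$ and $q=b_1=k-a-1$. For vertices $u,v$ at distance $i$, put $C(u,v)=\G_{i-1}(u)\cap\G_1(v)$ and $B(u,v)=\G_{i+1}(u)\cap\G_1(v)$. If $y$ lies on a geodesic from $u$ to $v$, then
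\begin{equation}\label{mono}
C(y,v)\subseteq C(u,v),\qquad B(u,v)\subseteq B(y,v),\qquad C(u,y)\subseteq B(v,y).
\end{equation}
So the $c_i$ are nondecreasing, the $b_i$ are nonincreasing, and $c_i\le b_j$ for positive $i,j$ with $i+j\le m$. In particular, $1\le b_i,c_i\le q$ for $1\le i<m$.

A \emph{block} is a maximal interval in $\{1,\dots,m-1\}$ on which $(c_i,a_i,b_i)$ is constant. Since $c_i-b_i$ increases from one block to the next, there are at most $2k-3$ blocks. The first one is the \emph{head}; it has triple $(1,a,q)$ and length $h$. A later block with triple $(q,a,1)$ must be the last one, and is called the \emph{tail}. Its length is $t$, with $t=0$ if there is no tail. The other blocks are \emph{inner}.

For an index $i$ in a block, put $\rho=\sqrt{b_ic_i}$. The principal submatrix of $\T$ on $\ell$ consecutive indices of this block has eigenvalues
\begin{equation}\label{path}
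a_i+2\rho\cos\frac{\nu\pi}{\ell+1}\qquad(\nu=1,\dots,\ell).
\end{equation}
We call $[a_i-2\rho,a_i+2\rho]\subseteq[-k,k]$ the \emph{band} of the block. Its right endpoint is $k-(\sqrt{b_i}-\sqrt{c_i})^2$. Thus at most two blocks share a right endpoint, and that of an inner block exceeds that of the head and the tail.

For distance-regular graphs the next lemma is known; part (c) is due to Ivanov \cite{iv} (see \cite[Thm.~5.9.8]{bcn}). We give a proof because only part of the array is available here.

\begin{lema}\label{blocks}
{\rm(a)} $t\le h$. \ {\rm(b)} If $h\ge2$, then $q\ge k/2$, and so $q\ge2$. \ {\rm(c)} A block that starts at $r\ge2$ has length at most $r$. Hence $m\le4^kh$.
\end{lema}
\begin{proof}
(a) If $t\ge1$, then $b_t\ge c_{m-t}=q$ and $c_t\le b_{m-t}=1$, so $t$ lies in the head.

(b) As $c_2=1$, each neighbourhood is a disjoint union of cliques of size $a+1<k$. So $a+1\le k/2$.

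(c) Suppose that the block contains $r,\dots,2r$. By (\ref{mono}) we then have:
\begin{itemize}
\item[$(*)$] If $y$ is on a geodesic from $u$ to $v$ and $r\le\partial(y,v)\le\partial(u,v)\le2r$, then $\partial(u,v')=\partial(u,y)+\partial(y,v')$ for every neighbour $v'$ of $v$.
\end{itemize}
Choose $u,y,z$ with $\partial(u,y)=r-1$, $\partial(y,z)=r$, and $\partial(u,z)=2r-1$.

First let $b_{r-1}=b_r$, so that $c_{r-1}<c_r$. Take $u'\in C(z,u)\setminus C(y,u)$. Since $B(y,u)=B(z,u)$, we have $\partial(y,u')=r-1$. By $(*)$, each $y'\in C(z,y)$ has $\partial(y',u')=r-1$. It therefore lies on a geodesic from $z$ to $u'$, and $B(y',u')=B(z,u')$. The sets $B(z,u')$ and $B(y,u')$ have equal size and only the first contains $u$, so there is a $v\in B(y,u')\setminus B(z,u')$. Then $\partial(v,y)=r$, and $C(v,y)$ contains both $C(z,y)$ and the nonempty set $C(u',y)$. These two are disjoint, so $c_r>c_r$, which is absurd.

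Now let $b_{r-1}>b_r$, and take $u'\in B(y,u)\setminus B(z,u)$. Let $z'\in\G_r(y)$ be equal or adjacent to $z$. By $(*)$ we have $\partial(u,z')=2r-1$. Also $\partial(u',z')\le2r-1$, since otherwise $(*)$ would give $\partial(u',z)=2r$. Using $(*)$ once more, each $y'\in C(z',y)$ has $\partial(y',u)=r$ and $\partial(y',u')\le r$. So all the sets $C(z',y)$ lie in $B(u,y)\setminus B(u',y)$, which has $b_{r-1}-b_r$ elements.

On the other hand, fix $z_1\in C(y,z)$. The set $C(z_1,y)\cup\big(B(z_1,y)\setminus B(z,y)\big)$ has more than $b_{r-1}-b_r$ elements, and we claim that each of its elements $y'$ lies in some $C(z',y)$. If $\partial(y',z)=r-1$, take $z'=z$. Otherwise $\partial(y',z)=\partial(y',z_1)=r$. Then $C(y',z)\ne C(y,z)$, and any $z'\in C(y',z)\setminus C(y,z)$ will do. This is a contradiction.

Finally, the second block starts at $h+1$, so $m\le2^{2k-4}(h+1)\le4^kh$.
\end{proof}

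\section{Inner blocks}\label{sec:inner}

The idea of this section comes from \cite{bdkm}. To the right of the band of the head the weights change quickly, while a set of conjugate algebraic integers cannot cluster too tightly. We use test vectors supported on one block, so that the unknown part of $\T$ plays no role. We also work at the edge of a band, where that block outweighs the earlier ones. Step 2 below is a finite form of the formula of Thouless \cite{th}.

\begin{propo}\label{inner}
Every inner block has length $O\big(d\,(k^5\log k/\log d)^{1/4}\big)$.
\end{propo}
\begin{proof}
Let some inner block have length $d/X$. Assume that $\log d>C_1k^5X^4\log k$, with $C_1$ a large absolute constant. Then $4^kX\le d^{1/100}$, and so $h\ge d^{0.99}$ by Lemma \ref{blocks}(c).

\smallskip\noindent\emph{Step 1: a block and a window.}
Define the \emph{size} of a block of length $\ell$ to be $\ell/\sqrt\rho$. Take an inner block of largest size. If an earlier block has the same right endpoint and at least $1/100$ of that size, take the earlier one instead. We obtain an inner block $\Bl=\{r,\dots,r+\ell-1\}$, with right endpoint $R$ and size $\varsigma\ge d/(100X\sqrt k)$. An earlier block with right endpoint $R$, if there is one, has size at most $\varsigma/100$. Put
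\[
\sqrt\varepsilon=\frac{\varsigma}{200\,d\,k^{3/2}},\qquad W=(R-\varepsilon,R),\qquad J=\varsigma\sqrt\varepsilon\ge\frac{d}{2\cdot10^6X^2k^{5/2}}\ge d^{0.9}.
\]
The difference of two band endpoints is an algebraic integer of degree at most $4$ whose conjugates lie in $[-2k,2k]$. So distinct endpoints differ by at least $(2k)^{-3}>2\varepsilon$. Hence each band contains $W$ or is disjoint from it, and the band of the head is disjoint from it.

The arcsine measure of a band $[L',R']$ has density $1/\big(\pi\sqrt{(R'-y)(y-L')}\big)$. Let $\sigma$ be the sum, over the blocks before $\Bl$, of the length of the block times the arcsine measure of its band. If $R'\ne R$, the density on $W$ is at most $k^{3/2}$, since $R'-L'\ge4$. A block with $R'=R$ and size $\varsigma'$ contributes at most $\varsigma'\sqrt\varepsilon/2$ to $\sigma(W)$. Therefore
\begin{equation}\label{few}
\sigma(W)\le d\varepsilon k^{3/2}+J/200=J/100.
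\end{equation}
Let $F(y)=\int\log|y-u|\,d\sigma(u)$. The potential of an arcsine measure is constant on its band, and its second derivative is at most $-1/(4k^2)$ on the rest of $[-k,k]$. Thus
\begin{equation}\label{concave}
F''\le-h/(4k^2)\quad\mbox{on }W.
\end{equation}

\noindent\emph{Step 2: the size of $P_r$ and $P_{r+1}$.}
Let $i\in\{r,r+1\}$. From the leading submatrix of $\T$ of order $i$, delete the indices $0$ and $r$ and the last index of each block before $\Bl$. By interlacing and (\ref{path}), the number of zeros of $P_i$ in any half-line differs from its $\sigma$-measure by at most $2k$.

Put $\eta=d^{-2}$ and let $y\in W$. The function $u\mapsto\log\max\{|y-u|,\eta\}$ has supremum norm and total variation $O(\log d)$ on $[-k,k]$. So its sum over the zeros of $P_i$ differs from its $\sigma$-integral by $O(k\log d)$. That integral is $F(y)+O(d\sqrt\eta)=F(y)+O(1)$, because an interval of length $u$ has arcsine measure $O(\sqrt u)$. Hence
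\begin{equation}\label{thouless}
\log|P_i(y)|\le F(y)+O(k\log d),
\end{equation}
and the reverse estimate also holds if $y$ is at distance at least $\eta$ from all zeros of $P_i$.

\smallskip\noindent\emph{Step 3: many eigenvalues of known weight.}
Let $\theta_1>\dots>\theta_\ell$ be the numbers (\ref{path}) for $\Bl$, and let $\theta_0=R$. Then $\theta_\nu-\theta_{\nu+1}\ge\eta$ and $R-\theta_\nu\le(\pi\nu/\varsigma)^2$. So at least $J/20$ of the disjoint intervals $(\theta_{6j+6},\theta_{6j})$ lie in $W$. By (\ref{few}) and Step 2, at most $J/100+4k$ zeros of $P_r$ lie in $W$. Hence at least $J/40$ of these intervals contain no zero of $P_r$. Fix one of them.

The submatrix of $\T$ on $\Bl$ has eigenvectors for $\theta_{6j+2},\theta_{6j+3},\theta_{6j+4}$. Some unit vector $\uu$ in their span vanishes at both ends of $\Bl$. Extend it by zeros. Then $\T$ acts on $\uu$ as the submatrix does, so
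\[
\sum_\lambda(\theta_{6j+1}-\lambda)(\lambda-\theta_{6j+5})\langle\uu,\vv_\lambda\rangle^2
=\big\langle(\theta_{6j+1}-\T)\uu,(\T-\theta_{6j+5})\uu\big\rangle\ge\eta^2.
\]
Thus $\G$ has an eigenvalue $\lambda\in(\theta_{6j+5},\theta_{6j+1})$ with
\[
\frac{\eta^2}{k^2(d+1)}\le\langle\uu,\vv_\lambda\rangle^2\le w(\lambda)\sum_{i\in\Bl}\hat p_i(\lambda)^2\le1.
\]
Since $\lambda$ is in the band of $\Bl$, the Chebyshev recurrence gives $|\hat p_i(\lambda)|\le\ell\big(|\hat p_r(\lambda)|+|\hat p_{r+1}(\lambda)|\big)$ for $i\in\Bl$. Moreover, $\kappa_{r+1}\ge\kappa_r$, and $\lambda$ is at distance at least $\eta$ from the zeros of $P_r$. So (\ref{thouless}) yields
\begin{equation}\label{weight}
-\log w(\lambda)=2F(\lambda)-2\log\kappa_r+O(k\log d).
\end{equation}
In this way we obtain a set $\Lambda\subset W$ of at least $J/40$ eigenvalues that satisfy (\ref{weight}).

\smallskip\noindent\emph{Step 4: the discriminant.}
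Partition all eigenvalues according to the value of $\lfloor-\log w(\lambda)/\sqrt d\rfloor$. There are $O(\sqrt d\log k)$ classes, so those with fewer than four elements of $\Lambda$ together contain at most $J/80$ elements of $\Lambda$. Hence some class $S$ satisfies
\[
|S\cap\Lambda|\ge4\quad\mbox{and}\quad|S\cap\Lambda|\ge p|S|,\qquad\mbox{where }p=\frac{J}{80(d+1)}.
\]
By (\ref{weight}), $F$ varies by $O(\sqrt d)$ on $S\cap\Lambda$. By (\ref{concave}), any three points $y_1<y_2<y_3$ of $S\cap\Lambda$ then satisfy $(y_2-y_1)(y_3-y_2)=O(k^2\sqrt d/h)$, which is at most $d^{-2/5}$. So every point of $S\cap\Lambda$ is within $d^{-1/5}$ of the smallest or the largest one. Some interval of length $d^{-1/5}$ therefore contains $j\ge\max\{2,p|S|/2\}$ elements of $S$, and (\ref{disc}) gives
\[
1\le(2k)^{|S|^2}d^{-j(j-1)/5}\le(2k)^{|S|^2}d^{-p^2|S|^2/40}.
\]
Hence $\log d\le40p^{-2}\log(2k)=O(k^5X^4\log k)$. This is a contradiction if $C_1$ is large enough.
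\end{proof}

\section{The head}\label{sec:head}

The bound in this section does not depend on the valency. Reduction modulo small primes was used for Moore polygons and related graphs in \cite{fug,ckn}, after the degrees of the eigenvalues had been bounded. Here we apply it directly to the rationality of the weights. Throughout this section and the next, we put
\[
\Omega(\lambda)=(k-\lambda)\big(k+(a+1)\lambda\big).
\]

\begin{theo}\label{head}
The length of the head satisfies $h\le(46d+91)/47$.
\end{theo}
\begin{proof}
Put $s=d-h$ and suppose that $d>47s+91$. Then $h\ge2$, so Lemma \ref{blocks}(b) applies.

\smallskip\noindent\emph{Step 1: a polynomial with a long gap.}
Define $F_0=1$, $F_1=x$, $F_2=(x-a)x-k$, and $F_{j+1}=(x-a)F_j-qF_{j-1}$ for $j\ge2$. These polynomials are orthogonal for a probability measure $\mu_0$. Since their recurrence agrees with that of the $P_j$ up to $P_{h+1}$, the measures $\mu$ and $\mu_0$ have the same moments up to degree $2h+1$. Hence $\int ZF_j\,d\mu_0=0$ for $j\le2h-d$, and
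\[
Z=\sum_{j=2h-d+1}^{d+1}\zeta_jF_j\qquad(\zeta_j\in\mathbb Q).
\]
Substitute $\lambda=a+\sqrt q\,(z+z^{-1})$, and put $\chi(z)=z+a/\sqrt q-(a+1)/(qz)$. Then
\[
\chi(z)\chi(z^{-1})=\Omega(\lambda)/q^2,\qquad\chi(z)-\chi(z^{-1})=(z-z^{-1})k/q.
\]
For $j\ge1$, induction gives
\begin{align*}
(z-z^{-1})F_j(\lambda)&=q^{j/2}\big(z^j\chi(z)-z^{-j}\chi(z^{-1})\big),\\
(z-z^{-1})\int\frac{F_j(y)-F_j(\lambda)}{y-\lambda}\,d\mu_0(y)&=q^{(j-1)/2}(z^j-z^{-j}).
\end{align*}
Let $E=\sum_j\zeta_jq^{j/2}z^j$ and $L=\chi E$. Write $L=z^\nu M$, where $M$ is a polynomial of degree $e$ with $M(0)\ne0$, and put $M^*=z^eM(z^{-1})$ and $N=2\nu+e$. Then $\nu+e=d+2$ and $e\le2s+2$, so
\begin{equation}\label{gap}
N=2d+4-e>46e+92.
\end{equation}
We have $(z-z^{-1})Z(\lambda)=L(z)-L(z^{-1})$, and hence
\[
f:=z^{d+2}(z-z^{-1})Z(\lambda)=z^NM-M^*.
\]
Call a root $z$ of $f$ \emph{ordinary} if $z\ne\pm1$ and $\Omega(\lambda)\ne0$. Ordinary roots are simple and correspond to eigenvalues $\lambda$. There are at most $10$ other roots, counted with multiplicity.

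\smallskip\noindent\emph{Step 2: the weights.}
Let $z$ be an ordinary root, so that $L(z)=L(z^{-1})$. As $d\le2h+1$, we have
\[
w(\lambda)Z'(\lambda)=\int\frac{Z(y)}{y-\lambda}\,d\mu_0(y)=\frac{E(z)-E(z^{-1})}{\sqrt q\,(z-z^{-1})}=-\frac{k\sqrt q\,L(z)}{\Omega(\lambda)}.
\]
In particular $L(z)\ne0$. Differentiating $L(z)-L(z^{-1})$ gives $\sqrt q\,(z-z^{-1})^2Z'(\lambda)=L(z)\Theta(z)$, where
\[
\Theta=N+\frac{zM'}{M}-\frac{z(M^*)'}{M^*}.
\]
So $w(\lambda)\Theta\,\Omega=-kq(z-z^{-1})^2$. In other words,
\begin{equation}\label{pencil}
G(z)=w(\lambda)H(z),\qquad\mbox{where}\quad G=-kq(z^2-1)^2MM^*,\quad H=z^2\,\Omega\,\Theta MM^*.
\end{equation}
Both $G$ and $H$ are nonzero polynomials in $z$ of degree at most $2e+4$.

They are linearly independent. Indeed, suppose that $\Theta\Omega=-\gamma kq(z-z^{-1})^2$ identically. Letting $z\to0$ gives $\gamma=N(a+1)/k$. Let $j\le e$ be the order of $M/M^*$ at $z=\sqrt q$, where $\lambda=k$. Letting $z\to\sqrt q$ gives $j(a+2)=\gamma(q-1)$. Since $q-1\ge q/2\ge k/4$, we obtain $e\ge j\ge N/8$, contrary to (\ref{gap}).

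\smallskip\noindent\emph{Step 3: the roots cluster $2$-adically.}
Embed the algebraic numbers in $\overline{\mathbb Q}_2$, with $\val(2)=1$. The valuation of a polynomial is the least valuation of a coefficient; by Gauss's lemma it is additive. Let $K$ be obtained by adjoining $\sqrt q$ to the maximal unramified extension of $\mathbb Q_2$. Its residue field is $\overline{\mathbb F}_2$, and it has a uniformizer $\varpi$ with $\val(\varpi)\in\{\frac12,1\}$. A bar denotes reduction to $\overline{\mathbb F}_2$, and $[\omega]\in K$ is the Teichm\"uller representative of $\omega\in\overline{\mathbb F}_2$. For a nonzero polynomial $U=\gamma\prod_i(z-\omega_i)$ over $\overline{\mathbb F}_2$, put $U^\sharp=[\gamma]\prod_i(z-[\omega_i])$. This lift is multiplicative.

Rescale $M$ by an element of $K$ so that $\val(M)=0$. Then $\bar f$ has degree at least $N$ and vanishes at $0$ to order at most $e$. So all but at most $2e+10$ of the $N+e$ roots of $f$ are ordinary and have valuation $0$. Call these roots \emph{good}.

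The polynomials in $\mathbb Q_2G+\mathbb Q_2H$ of nonnegative valuation form a free $\mathbb Z_2$-module $\mathcal P$ of rank two. Since the weights are rational, (\ref{pencil}) shows that each good root is a zero of an element of $\mathcal P\setminus2\mathcal P$. Choose a representative of each of the three nonzero classes of $\mathcal P/2\mathcal P$. Each has valuation $0$ or $\frac12$; in the second case divide it by $\varpi$. The product $\Phi\in K[z]$ of the three satisfies
\[
\deg\Phi\le6e+12,\qquad\val(\Phi)=0,\qquad\val(\Phi(z))\ge\val(\varpi)\ \mbox{ at every good root }z.
\]
Let $\delta_\omega$ be the multiplicity of $\omega$ as a root of $\bar\Phi$. Since $\Phi$ and $\bar\Phi^\sharp$ are congruent modulo $\varpi$, a good root $z$ with residue $\omega$ satisfies $\delta_\omega\val(z-[\omega])\ge\frac12$. In particular $\delta_\omega\ge1$, so
\begin{equation}\label{distinct}
\bar f\mbox{ has at most }(6e+12)+(2e+10)=8e+22\mbox{ distinct roots.}
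\end{equation}

Write $\equiv$ when the difference of two polynomials has valuation at least $\frac32$. Let $f_\omega$ be the monic polynomial whose roots are the $n_\omega$ good roots with residue $\omega$. Expand it in powers of $z-[\omega]$. The coefficient of $(z-[\omega])^{n_\omega-i}$ has valuation at least $i/(2\delta_\omega)$. So $f_\omega$ is congruent to a power of $z-[\omega]$ times a monic integral polynomial of degree at most $3\delta_\omega$. Multiplying these together, we obtain $f\equiv H_1S^\sharp$, where $S$ divides $\bar f$, $\val(H_1)=0$, and
\[
\deg H_1=\deg f-\deg S\le(2e+10)+3(6e+12)=20e+46.
\]
With $H_2=(\bar f/S)^\sharp$, which also has degree at most $20e+46$, this gives
\begin{equation}\label{lift}
H_2f\equiv H_1\bar f^\sharp.
\end{equation}

\noindent\emph{Step 4: the lift has no gap.}
Over $\overline{\mathbb F}_2$, write $z^N\bar M=\Delta U^Q$ and $\overline{M^*}=\Delta V^Q$, where $U$ and $V$ are coprime, $Q$ is a power of $2$, and $U/V$ is not a square. Then $\bar f=\Delta(U-V)^Q$. Write $U=z^uU_0$ with $U_0(0)\ne0$. We have
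\[
\deg(\Delta V^Q)\le e,\qquad Q\deg U_0\le e,\qquad N-e\le Qu\le Q\deg U\le N+e.
\]
The polynomial $U-V$ has at least $u$ roots, all nonzero. The polynomial $U'V-UV'$ is nonzero and has at most $2e/Q$ nonzero roots, and a root of $U-V$ of multiplicity $j$ is a root of it of multiplicity at least $j-1$. So $U-V$ has at least $(N-3e)/Q$ distinct roots. By (\ref{gap}) and (\ref{distinct}), $Q\ge4$.

Now $(U-V)^\sharp$ and $U^\sharp-V^\sharp$ are congruent modulo $\varpi$, so their $Q$-th powers are congruent modulo $4$. Reducing the binomial coefficients modulo $4$, we turn (\ref{lift}) into
\[
H_2\,(z^NM-M^*)\equiv H_1\Delta^\sharp\Big((U^\sharp)^Q+2(U^\sharp V^\sharp)^{Q/2}+(V^\sharp)^Q\Big).
\]
The left side, and the first and third terms on the right, involve only exponents that are at most $21e+46$ or at least $N-e$. The middle term involves only exponents between $(N-e)/2$ and $N/2+22e+46$. By (\ref{gap}) these ranges are disjoint, so the middle term is $\equiv0$. But its valuation is exactly $1$, a contradiction.
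\end{proof}

\begin{coro}\label{girth}
A connected regular graph of valency at least three with $d+1$ distinct eigenvalues has girth $g\le1.96\,d+8$.
\end{coro}
\begin{proof}
We may assume that $g\ge5$. By \cite[Lemma 3.3]{ddfgg} the graph is $m$-partially distance-regular with $m=\lfloor(g-1)/2\rfloor$, and $h=m-1$. So $g\le2h+4$, and Theorem \ref{head} applies.
\end{proof}

\section{The tail}\label{sec:tail}

We first show that a tail which is longer than the unknown part of the array determines that part.

\begin{propo}\label{tail}
If $t>d-m$, then $\G$ is distance-regular.
\end{propo}
\begin{proof}
Fix a vertex $o$, and call $\partial(o,u)$ the \emph{level} of $u$. Let $Y$ be the set of vertices of level at least $m-t$. By (\ref{mono}), each $u\in Y$ has at least $q$ lower neighbours and at most one higher neighbour.

Suppose that $u$ has a higher neighbour $u'$. Its lower neighbours lie in $\G_1(u)\cap\G_2(u')$, so there are exactly $q$ of them. Its neighbours on its own level are then the $a$ common neighbours of $u$ and $u'$, and these also have $u'$ as their higher neighbour.

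If $u$ has no higher neighbour, call it a \emph{top}. A top has level at least $m$, and its neighbours on the same level are tops. If $u$ has such a neighbour $u''$, then no common neighbour of $u$ and $u''$ is lower, since it would have two higher neighbours. In that case $u$ has at least $a+1$ neighbours on its own level, and so exactly $q$ lower ones.

Moving upwards from a vertex of $Y$ leads to a unique top, and adjacent vertices lead to equal or adjacent tops. So in a component of the subgraph induced on $Y$, all tops have the same level $j\ge m$ and the same number $c\in\{q,k\}$ of lower neighbours. Call $\tau=(j,c)$ the \emph{type} of the component. It suffices to show that only one type occurs, over all choices of $o$.

Let $\LL_\tau$ be the tridiagonal matrix, indexed by $0,\dots,j$, whose row $i$ has entries $(c_i,a_i,b_i)$ for $i<m$, $(q,a,1)$ for $m\le i<j$, and $(c,k-c)$ for $i=j$. Let $Z_\tau$ be its characteristic polynomial, which has simple roots. Expanding determinants, we get
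\[
Z=UP_m+VP_{m-1},\qquad Z_\tau=U_\tau P_m+V_\tau P_{m-1}.
\]
Here $\deg U=d+1-m$ and $\deg V=d-m$. Likewise $U_\tau$, the characteristic polynomial of $\LL_\tau$ on the indices $m,\dots,j$, has degree $j+1-m$, and $V_\tau$ has degree $j-m$ and is coprime to $U_\tau$.

For $i\le m$, the vector $P_i(\A)\e_o$ is $c_1\cdots c_i$ times the indicator of level $i$, and $P_i(\LL_\tau)\e_0=c_1\cdots c_i\,\e_i$. Evaluate $U(\A)P_m(\A)\e_o$ and $V(\A)P_{m-1}(\A)\e_o$ by multiplying by $\A$ one step at a time. All the vectors that occur are supported on levels at least $2m-d-1\ge m-t$, that is, inside $Y$. On a component of type $\tau$ they depend only on the level, and $\A$ acts on them as $\LL_\tau$ does. So $Z(\A)\e_o=0$ implies $Z(\LL_\tau)\e_0=0$. As $\e_0$ is a cyclic vector of $\LL_\tau$, it follows that $Z_\tau$ divides $Z$.

Suppose that two types $\tau=(j,c)$ and $\tau'=(j',c')$ occur. Then $U_\tau\ne U_{\tau'}$, because their degrees or the sums of their roots differ. Hence $U_\tau V_{\tau'}-U_{\tau'}V_\tau\ne0$. This polynomial has degree at most $j+j'+1-2m$. It vanishes at every common root of $Z_\tau$ and $Z_{\tau'}$, since $P_m$ and $P_{m-1}$ are coprime. Therefore
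\[
d+1\ge(j+1)+(j'+1)-(j+j'+1-2m)=2m+1.
\]
But then $t>d-m\ge m$, which is impossible.
\end{proof}

It remains to consider distance-regular graphs whose array is almost all head and tail. Bang, Koolen, and Moulton \cite{bkm} showed that for each $k$ there is an $\epsilon>0$ such that only finitely many have $D-h-t\le\epsilon h$. We need an explicit form of this. We compare a divisibility property of the discriminant with an upper bound in the manner of Fekete \cite{fek}.

\begin{propo}\label{headtail}
Let $\G$ be distance-regular, take $m=d$, and put $s=d+1-h-t$. Then $d=O(s\log k)$.
\end{propo}
\begin{proof}
We have $s\ge2$ and $d+1\le2h+s$. So we may assume that $h\ge40(s+1)$, and then $d+1\le3h$ and $q\ge2$. For an eigenvalue $\lambda$, put $x_\lambda=(\lambda-a)/\sqrt q$. Delete from $\T$ the indices outside the head and the tail, and the first index of the tail. By interlacing and (\ref{path}), for $0\le\varphi\le\pi$,
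\begin{equation}\label{edge}
\#\{\lambda:x_\lambda>2\cos\varphi\}\le h\varphi+s+1,\qquad\#\{\lambda:x_\lambda<-2\cos\varphi\}\le h\varphi+s+1.
\end{equation}

\noindent\emph{Step 1: the heavy eigenvalues avoid the edge of the band.}
Let $x_\lambda=2\cos\varphi$ with $0<\varphi<\pi$. Put $y_0=\sqrt{k/q}$ and $y_i=\hat p_i(\lambda)$ for $1\le i\le h$. Then $y_{i-1}+y_{i+1}=x_\lambda y_i$ for $1\le i<h$, and $y_0^2-x_\lambda y_0y_1+y_1^2=\Omega(\lambda)/(kq)$. So for some $\psi$,
\[
K(\lambda):=\sum_{i=1}^h\hat p_i(\lambda)^2=\frac{\Omega(\lambda)}{kq\sin^2\varphi}\sum_{i=1}^h\sin^2(i\varphi+\psi).
\]
The last sum lies between $h/2-1/(2\sin\varphi)$ and $h$.

On the band, the factor $k-\lambda$ of $\Omega$ lies between $(\sqrt q-1)^2$ and $(\sqrt q+1)^2\le34(\sqrt q-1)^2$. The other factor is linear, increasing, and nonnegative there. Hence, with $K_0=h(\sqrt q-1)^2(k+a(a+1))/(kq)$,
\[
K(\lambda)\le\frac{68K_0}{\sin^2\varphi}\quad(0<\varphi<\pi),\qquad K(\lambda)\ge\frac{K_0}{4\varphi^2}\quad\Big(\frac\pi h\le\varphi\le\frac\pi2\Big).
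\]

Taken over all eigenvalues, the numbers $w(\lambda)K(\lambda)$ lie in $[0,1]$ and have sum $h$. So at least $h/2$ of them are at least $1/6$. By (\ref{edge}), at least $h/4$ of the corresponding eigenvalues have $|x_\lambda|\le2\cos\frac1{10}$, and hence $\sin\varphi>\frac1{11}$. Therefore the set
\[
S=\{\lambda:w(\lambda)\ge1/(50000K_0)\}
\]
has $N\ge h/4$ elements. Since $w\le1/K$, none of them has $\pi/h\le\varphi\le1/500$. By (\ref{edge}), all but at most $2s+6\le5s$ elements of $S$ have $x_\lambda$ in $I=[-2,2\cos\frac1{500}]$. This interval has length $4\xi$, with $\xi<1$ an absolute constant.

\smallskip\noindent\emph{Step 2: a Vandermonde determinant.}
Let $V$ be the Vandermonde determinant of the $x_\lambda$ with $\lambda\in S$. Replace the monomials by the monic Chebyshev polynomials of $I$. The one of degree $i<N$ is bounded by $2\xi^i$ on $I$, and by $(2k+2)^i\le\xi^i(4k)^N$ at every $x_\lambda$. So
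\[
|V|\le N!\,2^N\xi^{N(N-1)/2}(4k)^{5sN}.
\]

For a lower bound, consider $Z(a+\sqrt q\,y)=\det\big((a+\sqrt q\,y)\boldsymbol I-\T\big)$. The entries of $\T$ are algebraic integers. Row $i$ of this determinant is divisible by $\sqrt q$ if $i-1,i,i+1$ all lie in the head or all lie in the tail, and there are at least $d+1-s-4$ such rows. As $s+4\le3s$, the polynomial $q^{3s/2}\prod_\lambda(y-x_\lambda)$ has algebraic integer coefficients. By Gauss's lemma, $q^{3s/2}$ times any product of distinct $x_\lambda$ is an algebraic integer. Each term of $V$ is a product of $N-1$ such products, so $q^{3s(N-1)/2}V$ is an algebraic integer. Its square is a nonzero rational number by (\ref{disc}), and hence $|V|\ge k^{-3sN/2}$.

The two bounds give $\frac12(N-1)\log(1/\xi)\le\log(2N)+O(s\log k)$. So $N=O(s\log k)$, and $d\le3h\le12N$.
\end{proof}

\section{From partial to whole distance-regularity}\label{sec:main}

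\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $\G$ be a connected regular graph of valency $k\ge3$ with $d+1$ distinct eigenvalues. If $\G$ is $m$-partially distance-regular for some $m\ge0.99\,d$, then $d\le\exp(Ck^{10})$.
\end{theo}
\begin{proof}
Suppose that $\log d>Ck^{10}$. By Proposition \ref{inner}, the total length $\ell$ of the inner blocks satisfies
\begin{equation}\label{total}
\ell=O\Big(d\Big(\frac{k^9\log k}{\log d}\Big)^{1/4}\Big)=O\Big(\frac{d}{C^{1/4}\log k}\Big).
\end{equation}
If $t\le d-m$, then for large $C$ we have
\[
h=m-1-t-\ell\ge2m-d-1-\ell\ge0.979\,d-1>(46d+91)/47,
\]
contrary to Theorem \ref{head}. So $t>d-m$, and $\G$ is distance-regular by Proposition \ref{tail}. We may then take $m=d$, and (\ref{total}) holds for this choice too. Now Proposition \ref{headtail} gives $d=O\big((\ell+2)\log k\big)$, which contradicts (\ref{total}) for large $C$.
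\end{proof}

By Proposition \ref{two}, it is enough to assume punctual distance-regularity at the two distances $m-1$ and $m$. The theorem also applies to $m$-walk-regular graphs, as these are $m$-partially distance-regular \cite[Prop.~3.15]{ddfgg}. For the problems of \cite{ddfgg} we obtain the following.

\begin{coro}\label{threshold}
Let $\G$ be a connected regular graph of valency $k\ge2$ with $d+1$ distinct eigenvalues, where $d>\exp(Ck^{10})$. If $\G$ is $\lceil0.99d\rceil$-partially distance-regular or $\lceil0.99d\rceil$-walk-regular, then it is distance-regular; in fact it is a cycle.
\end{coro}

Taking $m=d=D$ gives the Bannai--Ito conjecture in quantitative form.

\begin{coro}\label{bi}
A distance-regular graph of valency $k\ge3$ has diameter at most $\exp(Ck^{10})$.
\end{coro}

These results leave the problems of \cite{ddfgg} open when the valency is unrestricted. Corollary \ref{girth} only shows that large girth alone cannot produce examples with $m$ close to a large $d$. Nor do we reach the polynomial diameter bound that Chen \cite{chen} asks about; the exponential arises in Step 4 of the proof of Proposition \ref{inner}.

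We also do not expect $0.99$ to be optimal. The products of folded cubes with $K_2$ described in \cite[\S3.2]{ddfgg} are not distance-regular and have $m=(d-1)/2$, although their valency is unbounded. This suggests the following question.

\begin{problem}
Fix $k\ge3$ and $\epsilon>0$. Are there only finitely many graphs of valency $k$ that are $m$-partially distance-regular with $m\ge(\frac12+\epsilon)d$?
\end{problem}

\end{document}
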